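# Correlated sampling from log-concave measures in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties hold probability measures $\mu$ and $\nu$, share a random seed, and do not communicate. Correlated sampling asks each to draw from its own measure so that the two draws coincide as often as possible. A disagreement probability of order $\delta=\mathrm{TV}(\mu,\nu)$ is achievable, but the classical rules take time exponential in the dimension, and sampling one coordinate at a time loses a power of the dimension. We give a polynomial-time rule for log-concave measures presented by a value oracle. Its disagreement probability is at most $C\delta\log(e/\delta)+\varepsilon$, where $C$ is an absolute constant and $\varepsilon$ is the prescribed accuracy. The same holds for weighted matroid bases and high-temperature Ising models. As an application, we obtain polynomial-time replicable stochastic convex optimization with a sample size linear in the dimension. The starting point is the comparison of adapted and classical total variation due to Acciaio, Hou and Pammer, applied to a Gaussian observation process with logarithmically many steps.

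## 1. Introduction

Randomized procedures are often required to return the same answer when their input changes slightly. This need arises in similarity hashing, in rounding, in parallel repetition and in replicable statistics. The common tool is *correlated sampling*: a rule $\mathsf A$ that turns a measure $\mu$ and a seed into a sample of $\mu$ in such a way that, under a shared seed,
$$\mathbb P\big(\mathsf A(\mu)\ne\mathsf A(\nu)\big)\le 2\,\mathrm{TV}(\mu,\nu);$$
see [Bro97, KT02, Hol07]. No coupling does better than $\mathrm{TV}(\mu,\nu)$, so little is lost because neither run knows the other measure. On $\mathbb R^n$ with $n$ large, three difficulties appear.

- *Cost of generic rules.* They perform rejection sampling from a common reference measure, which typically takes exponentially many proposals.
- *Loss of sequential rules.* Correlating one coordinate at a time is efficient, but guarantees only $O(n)\,\mathrm{TV}(\mu,\nu)$. It already loses a factor $\sqrt n$ on Gaussian translates.
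- *Oracle access.* A general log-concave measure is known only through function values and is sampled by a Markov chain. A shared seed may bring two such chains close together, but correlated sampling requires equality.

Log-concave measures can be sampled in polynomial time. We ask whether they can be *correlated* in polynomial time, with a guarantee that does not deteriorate with the dimension, and we show that they can.

**Main Contributions.** For log-concave $\mu,\nu$ with $\delta=\mathrm{TV}(\mu,\nu)$, we construct a polynomial-time $\varepsilon$-accurate sampler satisfying
$$\mathbb P\big(\mathsf A(\mu)\ne\mathsf A(\nu)\big)\le C\min\{\delta\log(e/\delta),\ H(\mu,\nu)\}+\varepsilon,$$
where $H$ is the Hellinger distance (Theorem 2.6). No smoothness or isotropy is assumed. To our knowledge, the best general polynomial-time guarantee was previously the coordinatewise one, $O(n)\delta$. Theorem 2.7 gives the analogue on the discrete cube, and Theorem 2.10 gives the application to optimization.

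The proof uses the two ideas of Acciaio, Hou and Pammer [AHP25]. The first is that the best step-by-step coupling of two $T$-step processes fails with probability at most $2T-1$ times their total variation distance. We apply this to $T=O(\log n)$ increasingly precise Gaussian observations of the sample, in place of its $n$ coordinates. The second is that convolution turns closeness in position into closeness in total variation. In each step we move both runs *two* steps forward with the same Brownian motion, which keeps them close. We then move one step back along a Gaussian bridge, which can make them equal.

This already gives the bound $CT\delta\log(e/\delta)$. To remove $T$, we carry a sparse weighted family of paths and choose among them only at the end.

**Related Literature.** Correlated sampling turns differentially private algorithms into replicable ones, and under a cryptographic assumption no such conversion is efficient in general [BGH+23]. The question is therefore which families admit an efficient rule. For Gaussian translates it is tied to the tilings of [KORW08]. Hopkins et al. [HIK+24] note that the sample-optimal replicable estimators take exponential time, and they leave efficient tilings as their main open problem. Section 3 proves the Gaussian statement that we need. Our concern is the passage to measures with no product structure and no explicit formula. We have not seen the question posed in print in this generality.

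Coordinatewise correlated sampling is used for parallel generation in [AGR24]. Recent algorithms approximate the *value* of the total variation distance when both measures are given [ABG26, BCFM26], which is a different task.

Adapted total variation was introduced in [EP24], with a comparison constant exponential in $T$. For $T\asymp\log n$ that would cost a power of $n$, so the linear constant of [AHP25] matters here.

Several other ingredients are borrowed.

- The observation process is Eldan's stochastic localization [Eld13, EM22]. Covariance bounds on its tilts were used for stable sampling in [EMS22] and for parallel sampling in [AHL+23].
- Merging nearby trajectories in one random step is the one-shot coupling of [RR02].
- Our thinning rule averages the threshold sampling of [DLT05] against the sine-squared profile of [KORW08]. It is arranged on a tree as in divide-and-conquer sequential Monte Carlo [LJN+17].
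- The stopping arguments follow the weak-type martingale inequalities of Burkholder and Gundy [Bur66, Gun68].

**Organization of the paper.** Section 2 states the results. Section 3 represents Gaussian measures by sparse random ones. Section 4 analyzes one step of the sampler, and Section 5 combines the steps. Section 6 treats the applications.

**Notations.** We write $|\cdot|$ for the Euclidean norm and $\mathbb B(x,r)$ for a closed ball. We set
$$\mathrm{TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|,\qquad H^2(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2,$$
so that $H^2\le\mathrm{KL}$. This $\mathrm{TV}$ is half the one in [AHP25]. The function $\varphi(s)=s\log(e/s)$, with $\varphi(0)=0$, is increasing and concave on $[0,1]$. The letter $C$ denotes absolute constants that may change from line to line.

Cost means the expected number of oracle calls and operations on real numbers, including rounding and elementary functions. The seed is a family of independent random variables indexed by finite strings of integers. A run reads only the entries it needs.

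## 2. Main Results

We first recall the comparison from [AHP25]. We then state a general theorem and specialize it.

### 2.1 Correlated samplers and adapted total variation

**Definition 2.1.** A seeded algorithm $\mathsf A$ is *$\varepsilon$-accurate* for a target measure if its output law is within $\varepsilon$ of that target in total variation. Its *disagreement* on $(\mu,\nu)$ is $\mathbb P(\mathsf A(\mu)\ne\mathsf A(\nu))$, where both runs use the same seed.

Let $P,Q$ be laws on $(\mathbb R^n)^J$, with one-step kernels $P_x,Q_x$ given the past $x$. Let $\pi_0$ be the unit mass on the empty path, and put $\pi_{j+1}(dx,dz)=\pi_j(dx)(P_x\wedge Q_x)(dz)$. The adapted total variation $\mathrm{ATV}(P,Q)$ is the least probability of disagreement among bicausal couplings.

**Theorem 2.2** ([AHP25, Theorem 2.5 and Lemma 3.2]).
$$\sum_{j=0}^{J-1}\int \mathrm{TV}(P_x,Q_x)\,\pi_j(dx)=\mathrm{ATV}(P,Q)\le(2J-1)\,\mathrm{TV}(P,Q).$$

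### 2.2 Correlated sampling under a covariance condition

For $t\ge0$ and $y\in\mathbb R^n$, define the *tilt*
$$\mu_{t,y}(dx)\propto e^{\langle y,x\rangle-t|x|^2/2}\mu(dx).$$
Fix $R>0$ and times $0=t_0<\dots<t_{T+1}$ whose increments $\Delta_k=t_{k+1}-t_k$ satisfy $\Delta_k\le\Delta_{k+1}\le2\Delta_k$.

**Assumption 2.3** (Tilted covariance). The measure $\mu$ is supported in $\mathbb B(0,R)$, and
$$\operatorname{Cov}(\mu_{t,y})\preceq\Delta_k^{-1}I\qquad\text{for all }k<T,\ t\in[t_k,t_{k+2}],\ y\in\mathbb R^n.$$

A *tilt oracle* returns an independent point of $\mathbb B(0,R)$ whose law is within a requested total variation tolerance of $\mu_{t,y}$.

**Theorem 2.4.** *Let $\varepsilon\in(0,1/2)$. There are two algorithms using a tilt oracle, both $\varepsilon$-accurate for $\mu*N(0,I/t_T)$, with the following guarantees for all $\mu,\nu$ satisfying Assumption 2.3. Put $\delta=\mathrm{TV}(\mu,\nu)$.*

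1. *The first has cost $\operatorname{poly}(nT/\varepsilon)$ and disagreement at most $CT\varphi(\delta)+\varepsilon$.*
2. *The second has cost $e^{2\pi\sqrt T}\operatorname{poly}(nT/\varepsilon)$ and disagreement at most $C\min\{\varphi(\delta),H(\mu,\nu)\}+\varepsilon$.*

*Every oracle call has tolerance at least $1/\operatorname{poly}(nT/\varepsilon)$, $t\le t_{T+1}$, and $|y|\le(Rt_{T+1}+\sqrt{t_{T+1}})\operatorname{poly}(nT/\varepsilon)$.*

### 2.3 Log-concave measures and measures on the cube

**Definition 2.5.** Let $b\ge1$. A log-concave measure $\mu\propto e^{-V}$ is *$(R,r,b)$-presented* if we are given:

- a value oracle for the convex function $V$, which is $+\infty$ outside $\mathbb B(0,R)$;
- a point $x_0$ such that $V\le\inf V+b$ on $\mathbb B(x_0,r)$.

This includes the uniform measure on a convex body given by a membership oracle and inner and outer balls. The two parties share $(R,r,b)$, but their oracles and points $x_0$ may differ.

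**Theorem 2.6.** *Let $\varepsilon\in(0,1/2)$ and $\kappa=nbR/(r\varepsilon)$. For $(R,r,b)$-presented log-concave measures there are $\varepsilon$-accurate samplers with*

1. *cost $\operatorname{poly}(n,1/\varepsilon,\log\kappa)$ and disagreement at most $C\varphi(\delta)\log\kappa+\varepsilon$;*
2. *cost $\operatorname{poly}(n,1/\varepsilon)\,e^{O(\sqrt{\log\kappa})}$ and disagreement at most $C\min\{\varphi(\delta),H(\mu,\nu)\}+\varepsilon$.*

**Theorem 2.7.** *Let $\Lambda\ge1$ and $\varepsilon\in(0,1/2)$. Consider measures on $\{-1,1\}^n$ that have a tilt oracle and satisfy $\operatorname{Cov}(\mu_{0,y})\preceq\Lambda I$ for all $y$. There are samplers, $\varepsilon$-accurate for $\mu$ itself, with the costs and disagreements of Theorem 2.4 for $T=\lceil2\Lambda\log(2n/\varepsilon)\rceil$. In particular, the bound free of $T$ holds at polynomial cost when $\Lambda=O(\log n)$.*

**Example 2.8.** Weighted bases of a matroid, and in particular weighted spanning trees, have a log-concave generating polynomial [AOV18]. The indicator vector of a basis therefore has covariance at most the diagonal matrix of its marginals, which gives $\Lambda=4$. The basis-exchange walk is a polynomial-time tilt oracle [ALOV19].

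For Ising models $\mu(x)\propto e^{\langle x,Ax\rangle/2+\langle h,x\rangle}$ with $0\preceq A\preceq(1-\gamma)I$, [EKZ22] proves
$$\gamma\operatorname{Var}f\le\sum_i\mathbb E\operatorname{Var}(f\mid x_{-i})\qquad\text{for every }h.$$
Linear $f$ give $\Lambda=1/\gamma$. Glauber dynamics is a polynomial-time tilt oracle when $1/\gamma$ and $|h|$ are polynomially bounded.

**Remark 2.9.** Every $\varepsilon$-accurate sampler has disagreement at least $\delta-2\varepsilon$. Apart from the additive error, Theorem 2.6(2) is thus optimal up to the factor $\log(e/\delta)$, and up to a constant whenever $H\asymp\delta$. We do not know whether this logarithm can be removed. We also do not obtain a cost polylogarithmic in $1/\varepsilon$.

### 2.4 Replicable convex optimization

Let $K$ be a convex body with $\mathbb B(0,r)\subseteq K\subseteq\mathbb B(0,1)$, given by a membership oracle. Let the losses $f(\cdot,z)$ be convex and $1$-Lipschitz on $K$, given by a value oracle. Put $F(x)=\mathbb E f(x,z)$, where the law of $z$ is unknown.

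**Theorem 2.10.** *For $\alpha,\rho\in(0,1/2)$ there is an algorithm of cost $\operatorname{poly}(n,1/\alpha,1/\rho,1/r)$ that uses*
$$N=O\Big(\frac{n+\log(1/\rho)}{\alpha^2\rho^2}\Big)$$
*samples and has the following properties. With probability at least $1-\rho$ it returns $x\in K$ with $F(x)\le\min_KF+\alpha$. Two runs with independent samples and the same seed return the same point with probability at least $1-\rho$.*

## 3. Linking Gaussian measures with sparse clouds

A *cloud* is a nonnegative summable function $W$ on a countable set of labels, where each label $v$ has a location $x_v\in\mathbb R^n$. Our locations depend on the seed but never on the input measure. A random cloud *represents* a probability measure $\pi$ if
$$\mathbb E\sum_vW(v)1_A(x_v)=\pi(A)\qquad\text{for all Borel sets }A.$$

### 3.1 Selection and thinning

To *select* from $W$, take fresh independent standard exponential variables $\xi_v$ and return the location of the label minimizing $\xi_v/W(v)$. If $W=0$, return the origin. This is the classical exponential race.

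**Lemma 3.1.** *Let $W$ represent $\pi$, and put $d=\mathbb E\big|\|W\|_1-1\big|$. Then the selected point has law within $d$ of $\pi$. If $W'$ is another random cloud with the same labels and locations, then selections using the same $\xi_v$ differ with probability at most $2\mathbb E\|W-W'\|_1+2d$.*

*Proof.* Given $W\neq0$, label $v$ wins with probability $W(v)/\|W\|_1$. The conditional probability of a set $A$ thus differs from $\sum_vW(v)1_A(x_v)$ by at most $|\|W\|_1-1|$. This also holds when $W=0$, which proves the first claim.

Both runs choose $v$ if $\xi_v/(W\wedge W')(v)<\xi_u/(W\vee W')(u)$ for all $u\ne v$. Given the clouds, this event has probability at least $(W\wedge W')(v)/\|W\vee W'\|_1$. Summing over $v$, the conditional disagreement is at most $\|W-W'\|_1/\|W\vee W'\|_1$. This is at most $2\|W-W'\|_1$ unless $\|W\|_1<1/2$, an event of probability at most $2d$. ∎

For $\tau\in(0,1)$ and $L>0$, define the probability density
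$$\psi(s)=\frac2L\sin^2\Big(\frac{\pi(s-\log\tau)}L\Big)\quad\text{on }[\log\tau-L,\log\tau].$$
For $p\ge0$ and $u\in(0,1)$, put
$$w(p,u)=\int\psi(s)\max(p,e^s)\,1_{\{u\le pe^{-s}\}}\,ds .$$
This integral has an elementary closed form. To *thin* a cloud, replace each $W(v)$ by $w(W(v),U_v)$, where the $U_v$ are fresh independent uniform variables.

**Lemma 3.2.** *For $U$ uniform on $(0,1)$ and $p,p'\ge0$:*

1. $\mathbb Ew(p,U)=p$ *and* $\mathbb E|w(p,U)-w(p',U)|=|p-p'|$;
2. $\operatorname{Var}w(p,U)\le\tau p$ *and* $\mathbb P(w(p,U)>0)\le pe^L/\tau$;
3. $\mathbb E\big(\sqrt{w(p,U)}-\sqrt{w(p',U)}\big)^2\le(1+4\pi^2/L^2)(\sqrt p-\sqrt{p'})^2$.

*Proof.* For fixed $s$, the variable $\max(p,e^s)1_{\{U\le pe^{-s}\}}$ has mean $p$ and is nondecreasing in $p$. Its second moment is $p\max(p,e^s)\le p^2+\tau p$. For $s$ in the support of $\psi$, it vanishes unless $U\le pe^L/\tau$. Averaging over $s$, with Jensen's inequality for the second moment, gives (1) and (2).

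For (3) we may assume $p,p'>0$. Substituting $s=\log p+z$ gives
$$g_p(u):=\frac{w(p,u)}p=\int\psi(\log p+z)\,\max(1,e^z)1_{\{u\le e^{-z}\}}\,dz .$$
For each $z$, the function $u\mapsto\max(1,e^z)1_{\{u\le e^{-z}\}}$ is a probability density that does not depend on $p$. Hellinger distance decreases under Markov kernels, and $\|(\sqrt\psi)'\|_2=\pi/L$. Hence
$$\|\sqrt{g_p}-\sqrt{g_{p'}}\|_2\le\frac\pi L\,|\log(p/p')|.$$
The left side of (3) equals
$$(\sqrt p-\sqrt{p'})^2+\sqrt{pp'}\,\|\sqrt{g_p}-\sqrt{g_{p'}}\|_2^2.$$
Finally, $\sqrt{pp'}\log^2(p/p')\le4(\sqrt p-\sqrt{p'})^2$, because the geometric mean of $\sqrt p$ and $\sqrt{p'}$ is at most their logarithmic mean. ∎

### 3.2 Gaussian clouds

Fix $\eta\in(0,1/2)$ and $a=\eta/(2\sqrt n)$. Give $z\in\mathbb Z^n$ the location $x_z=a(z+U)$, where $U$ is uniform on $[0,1)^n$.

**Proposition 3.3.** *There are random clouds $(\Gamma^\theta)_{\theta\in\mathbb R^n}$ on these labels, built from one seed, with the following properties.*

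1. *$\Gamma^\theta$ represents $N(\theta,I)$, and $\mathbb E\|\Gamma^\theta\|_1^2\le1+\eta^2$.*
2. *$\mathbb E\|\sqrt{\Gamma^\theta}-\sqrt{\Gamma^{\theta'}}\|_2^2\le|\theta-\theta'|^2$ and $\mathbb E\|\Gamma^\theta-\Gamma^{\theta'}\|_1\le2\min(1,|\theta-\theta'|)$.*
3. *The restriction of $\Gamma^\theta$ to the labels with $\|x_z-\theta\|_\infty\le\sqrt{2\log(2n/\eta)}$ omits expected mass at most $\eta$, and can be listed at cost $\operatorname{poly}(n/\eta)$.*

*Proof.* Let $g$ be the standard Gaussian density on $\mathbb R$. Take a binary tree of depth $D=\lceil\log_2n\rceil$ whose leaves are the coordinates. Leaf $i$ carries the cloud
$$j\mapsto a\,g(a(j+U_i)-\theta_i),\qquad j\in\mathbb Z.$$
An internal node carries the tensor product of its children's clouds, thinned with $\tau=\eta^2/(4n)$ and $L=2\pi\sqrt D$. Different nodes use independent randomness, so sibling clouds are independent. Let $\Gamma^\theta$ be the cloud at the root.

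(1) Leaf $i$ represents $N(\theta_i,1)$. By independence and Lemma 3.2(1), the root represents the product of these measures.

The mass of a leaf has mean $1$ and differs from $1$ by at most $a\int|g'|\le a$. By Lemma 3.2(2), the mass $M$ of a node and the masses $M_1,M_2$ of its children satisfy
$$\mathbb EM^2\le\mathbb EM_1^2\,\mathbb EM_2^2+\tau\le(1+\tau)\,\mathbb EM_1^2\,\mathbb EM_2^2 .$$
At the root this gives $(1+a^2)^n(1+\tau)^n\le e^{\eta^2/2}\le1+\eta^2$.

(2) For random clouds of expected mass one,
$$\mathbb E\|\sqrt W-\sqrt{W'}\|_2^2=2-2\,\mathbb E\sum\sqrt{WW'}.$$
The last expectation lies in $[0,1]$ and is multiplicative over independent tensor products. So the left side is subadditive over such products. Each thinning multiplies it by at most $1+1/D$. At leaf $i$ it equals $2(1-e^{-(\theta_i-\theta_i')^2/8})\le(\theta_i-\theta_i')^2/4$. At the root it is therefore at most $(e/4)|\theta-\theta'|^2$.

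The $\ell^1$ bound follows from Cauchy–Schwarz, since $\mathbb E\|\sqrt W+\sqrt{W'}\|_2^2\le4$.

(3) The omitted mass is bounded by (1) and the Gaussian tail bound. The weight of a label depends only on the weights of its two parts and on its own uniform variable. So the restriction can be computed from the leaves upward.

A restricted leaf has $\operatorname{poly}(n/\eta)$ labels. An internal node has at most $e^L/\tau=\operatorname{poly}(n/\eta)$ nonzero weights in expectation. The work at a node is polynomial in $n$ times the product of its children's support sizes, and these sizes are independent. ∎

## 4. Linking one sampling step with the likelihood ratio

Throughout Sections 4 and 5, $\mu$ and $\nu$ satisfy Assumption 2.3. Expectations involving the process $Y$ below are taken under $\mu$ unless stated otherwise.

### 4.1 Two steps forward and one step back

Let $X\sim\mu$, and let $Y_t-tX$ be a Brownian motion independent of $X$. Put
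$$h^\mu(t,y)=\int e^{\langle y,x\rangle-t|x|^2/2}\mu(dx),\qquad m^\mu=\nabla_y\log h^\mu,\qquad \ell=h^\nu/h^\mu .$$
Thus $m^\mu(t,y)$ is the mean of $\mu_{t,y}$, and $\nabla_ym^\mu$ is its covariance. The law of $(Y_s)_{s\le t}$ has density $h^\mu(t,Y_t)$ with respect to Wiener measure. Bayes' rule and Girsanov's theorem give the following standard facts; see [EM22].

- $Y$ is Markov, and its bridges are Brownian bridges whatever $\mu$ is.
- Given the path up to time $t$, $X$ has law $\mu_{t,Y_t}$. Hence $m^\mu(t,Y_t)$ is a martingale.
- $dY_t=m^\mu(t,Y_t)\,dt+dB_t$ for a Brownian motion $B$.
- $\ell(t,\cdot)$ is the density of the $\nu$-law of $Y_t$ with respect to its $\mu$-law, and
$$d\ell(t,Y_t)=\ell(t,Y_t)\,\big\langle(m^\nu-m^\mu)(t,Y_t),dB_t\big\rangle .$$

We abbreviate $\ell_k=\ell(t_k,\cdot)$.

Fix $k<T$ and $y$. Put $S=\Delta_k+\Delta_{k+1}\le3\Delta_k$ and $\sigma_k^2=\Delta_k\Delta_{k+1}/S$. Given a Brownian motion $B$, solve
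$$dZ_s=m^\mu(t_k+s,y+Z_s)\,ds+dB_s,\qquad Z_0=0,\quad s\le S.$$
The drift is bounded and $\Delta_k^{-1}$-Lipschitz, so there is a unique strong solution. Define
$$\theta=\theta_{k,y}=\frac{\Delta_k}{S\sigma_k}Z_S,\qquad\text{and note that}\qquad\frac{\Delta_k}{S\sigma_k}\le\frac1{\sqrt S}.\tag{4.1}$$
By the bridge property, if $G$ is an independent standard Gaussian vector, then
$$y+\sigma_k(\theta+G)\ \text{ has the law of }Y_{t_{k+1}}\text{ given }Y_{t_k}=y.\tag{4.2}$$
Let $Z'$ and $\theta'$ be the corresponding objects for $\nu$, with the same $y$ and the same $B$.

### 4.2 Stability of the step

For $\lambda\in(0,1/4]$, define the convex function
$$\Phi_\lambda(x)=\begin{cases}(x-1)^2,&|x-1|\le2\lambda,\\4\lambda|x-1|-4\lambda^2,&\text{otherwise.}\end{cases}$$
For $x\ge0$ it satisfies
$$\Phi_\lambda(x)\le4\lambda|x-1|,\qquad\Phi_\lambda(x)\le\min\{(x-1)^2,|x-1|\}\le9(\sqrt x-1)^2.\tag{4.3}$$
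Put $\bar\ell=\ell_{k+2}(y+Z_S)/\ell_k(y)$. Then $\delta_k(y):=\frac12\mathbb E|\bar\ell-1|$ is the total variation distance between the $\mu$-law and the $\nu$-law of $Y_{t_{k+2}}$ given $Y_{t_k}=y$.

**Lemma 4.1.** *If $|c-1|\le\lambda\le1/4$, then*
$$\mathbb E\min(\lambda^2,|\theta-\theta'|^2)\le5e^6\big(\mathbb E\Phi_\lambda(c\bar\ell)-\Phi_\lambda(c)\big).$$
*In particular, $\mathbb E\min(1,4|\theta-\theta'|)\le C\varphi(\delta_k(y))$.*

*Proof.* Let $u_s=(m^\nu-m^\mu)(t_k+s,y+Z_s)$ and $Q=\int_0^S|u_s|^2ds$. Since $m^\nu$ is $\Delta_k^{-1}$-Lipschitz, Gronwall's inequality gives
$$|Z_S-Z_S'|\le e^3\int_0^S|u_s|\,ds\le e^3\sqrt{SQ}.$$
By (4.1), $|\theta-\theta'|^2\le e^6Q$.

The process $L_s=c\,\ell(t_k+s,y+Z_s)/\ell_k(y)$ satisfies $dL=L\langle u,dB\rangle$. It is a martingale because $u$ is bounded. Let $\zeta$ be the minimum of $S$ and the first time at which $|L-1|=2\lambda$.

The function $\Phi_\lambda$ is quadratic on $[1-2\lambda,1+2\lambda]$ and convex everywhere. Optional stopping therefore gives
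$$q:=\mathbb E(L_\zeta-c)^2=\mathbb E\Phi_\lambda(L_\zeta)-\Phi_\lambda(c)\le\mathbb E\Phi_\lambda(c\bar\ell)-\Phi_\lambda(c).$$
Up to time $\zeta$ we have $L\ge1/2$, so Itô's isometry yields $\mathbb E\int_0^\zeta|u_s|^2ds\le4q$. On $\{\zeta<S\}$ we have $|L_\zeta-c|\ge\lambda$, so $\lambda^2\,\mathbb P(\zeta<S)\le q$. Hence $\mathbb E\min(\lambda^2,Q)\le5q$, which proves the first claim.

For the second, take $c=1$ and use (4.3) to obtain $\mathbb P(|\theta-\theta'|>\lambda)\le\min(1,C\delta_k(y)/\lambda)$. Now integrate over $\lambda\in(0,1/4]$. ∎

### 4.3 Computing the step

In $\Gamma^\theta$, the seed of the cloud is taken independent of $B$.

**Lemma 4.2.** *At cost $\operatorname{poly}(n/\eta)$ one can compute a finite cloud $\widetilde\Gamma$ with*
$$\mathbb E\|\widetilde\Gamma\|_1\le1,\qquad\mathbb E\|\widetilde\Gamma-\Gamma^\theta\|_1\le C\eta.$$
*The vector arguments of all oracle calls, and the points $y+\sigma_kx_z$ with $\widetilde\Gamma(z)>0$, lie within distance $(RS+\sqrt S)\operatorname{poly}(n/\eta)$ of $y$.*

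*Proof.* Put $N=\lceil n/\eta^2\rceil$ and $s_j=jS/N$. Starting from $\widehat Z_0=0$, set
$$\widehat Z_{j+1}=\widehat Z_j+\tfrac SN\widehat m_j+B_{s_{j+1}}-B_{s_j},$$
where $\widehat m_j$ is the average of $N$ oracle samples from $\mu_{t_k+s_j,\,y+\widehat Z_j}$.

Suppose first that the samples are exact. Then $\widehat m_j$ has expected error at most $\sqrt{n/(\Delta_kN)}$. The martingale $M_s=m^\mu(t_k+s,y+Z_s)$ has increments whose second moments $v_j=\mathbb E|M_{s_{j+1}}-M_{s_j}|^2$ satisfy
$$\sum_jv_j\le\operatorname{tr}\operatorname{Cov}(\mu_{t_k,y})\le n/\Delta_k.$$
The errors $e_j=\mathbb E|\widehat Z_j-Z_{s_j}|$ obey
$$e_{j+1}\le\Big(1+\frac3N\Big)e_j+\frac SN\Big(\sqrt{\frac n{\Delta_kN}}+\sqrt{v_j}\Big).$$
By Cauchy–Schwarz, $e_N\le2e^3S\sqrt{n/(\Delta_kN)}$. Defining $\widehat\theta$ from $\widehat Z_N$ as in (4.1), we get $\mathbb E|\widehat\theta-\theta|\le C\eta$.

With tolerance $\eta/N^2$, the actual samples can be coupled to equal exact ones except with probability $\eta$. Hence $\mathbb E\min(1,|\widehat\theta-\theta|)\le C\eta$.

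If some $|B_{s_j}|$ exceeds $\sqrt{nS/\eta}$, return the zero cloud without making any call. By Doob's inequality this has probability at most $\eta$. Otherwise return the restriction of $\Gamma^{\widehat\theta}$ from Proposition 3.3(3). The error bound follows from Proposition 3.3(2) and (3). The distance bound follows from $|\widehat Z_j|\le RS+\sqrt{nS/\eta}$. ∎

## 5. Linking disagreement with total variation

This section proves Theorem 2.4. We take $\eta=\varepsilon/(C_0T)$ with a sufficiently large absolute constant $C_0$. For both algorithms, the stated bounds on the oracle calls follow by summing the distance bound of Lemma 4.2 over the steps.

### 5.1 Proof of Theorem 2.4(1)

Start at $y=0$. At step $k$, use a fresh seed indexed by $k$ to compute $\widetilde\Gamma$, select a point $x$ from it, and replace $y$ by $y+\sigma_kx$. After $T$ steps return $y/t_T$. The cost is $\operatorname{poly}(nT/\varepsilon)$.

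*An ideal chain.* Select instead from $\Gamma^\theta$. By Lemma 3.1 and Proposition 3.3(1), the selected point has conditional law within $\eta$ of $N(\theta,I)$. Using a maximal coupling and auxiliary randomness, alter it with probability at most $\eta$ so that this law is exact. Call the resulting chains $(y_k)$ and $(y'_k)$ for $\mu$ and $\nu$.

By (4.2), each chain moves according to its own observation kernel, conditionally on the joint past. By Lemmas 3.1 and 4.2, each actual run follows its ideal chain except with probability $CT\eta$. This proves the accuracy claim.

Let $E_k=\{y_j=y_j'\text{ for all }j\le k\}$. Lemma 3.1, Proposition 3.3(2) and Lemma 4.1 give
$$\mathbb P(E_k\setminus E_{k+1})\le C\,\mathbb E\varphi\big(1_{E_k}\delta_k(y_k)\big)+4\eta.\tag{5.1}$$

*Summing the steps.* We claim that
$$\sum_{k<T}\mathbb E\big[1_{E_k}\delta_k(y_k)\big]\le2T\delta.\tag{5.2}$$
Let $P,Q$ be the laws of $(Y_{t_2},Y_{t_4},\dots,Y_{t_{2J}})$ under $\mu$ and $\nu$, where $J=\lceil T/2\rceil$. Data processing gives $\mathrm{TV}(P,Q)\le\delta$.

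The diagonal part of any coupling is dominated by the minimum of its marginals. By induction on $j$, the law of $(y_2,\dots,y_{2j})$ restricted to $E_{2j}$ is therefore dominated by the measure $\pi_j$ of Theorem 2.2. That theorem bounds the terms of (5.2) with $k$ even by $(2\lceil T/2\rceil-1)\delta$.

The same argument for $(Y_{t_1},Y_{t_3},\dots)$, with $J=\lfloor T/2\rfloor+1$, bounds the odd terms by $(2\lfloor T/2\rfloor+1)\delta$. This proves (5.2).

By (5.1), (5.2) and concavity,
$$\mathbb P(E_T^c)\le CT\varphi(\min(1,2\delta))+4T\eta\le2CT\varphi(\delta)+4T\eta.$$
Passing to the actual runs adds at most $CT\eta$. ∎

### 5.2 Proof of Theorem 2.4(2)

We now postpone the selection until the last step.

*Construction.* Labels are strings $v=(z_1,\dots,z_k)$ with $z_i\in\mathbb Z^n$, and $|v|=k$ denotes their length. Each label has its own independent Brownian motion $B_v$, its own Gaussian clouds $\Gamma_v^\theta$ with locations $x_{v,z}$, and its own uniform variable $U_v$.

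Let $\theta_v$ be $\theta_{k,y_v}$ computed from $B_v$. Starting from $y_\emptyset=0$ and $W(\emptyset)=1$, define
$$y_{vz}=y_v+\sigma_kx_{v,z},\qquad W(vz)=w\big(W(v)\,\Gamma_v^{\theta_v}(z),\,U_{vz}\big),\tag{5.3}$$
where thinning uses $\tau=\eta^2$ and $L=2\pi\sqrt T$. The locations $y_v$ do not depend on $\mu$. Write $W_k$ for the cloud on labels of length $k$.

The algorithm computes $\widetilde W$ by (5.3), with $\widetilde\Gamma$ in place of $\Gamma^{\theta_v}_v$. It selects a point $y$ from $\widetilde W_T$ and returns $y/t_T$.

*Cost and accuracy.* By Lemma 3.2(2), the expected number of nonzero weights at each step is at most $e^L/\eta^2$. Together with Lemma 4.2, this gives the stated cost.

By (4.2) and unbiasedness, for bounded measurable $g$,
$$\mathbb E\sum_{|v|=k}W(v)\,g(y_{z_1},y_{z_1z_2},\dots,y_v)=\mathbb Eg(Y_{t_1},\dots,Y_{t_k}).\tag{5.4}$$
The clouds of different labels are conditionally independent. Hence Proposition 3.3(1) and Lemma 3.2(2) give
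$$\mathbb E\|W_{k+1}\|_1^2\le(1+\eta^2)\,\mathbb E\|W_k\|_1^2+\eta^2\le(1+\eta^2)^2\,\mathbb E\|W_k\|_1^2.$$
It follows that $\mathbb E|\|W_T\|_1-1|\le2\sqrt T\eta$.

Thinning preserves expected $\ell^1$ distances, so by Lemma 4.2 each step adds at most $C\eta$ to $\mathbb E\|W_k-\widetilde W_k\|_1$. By Lemma 3.1, the algorithm is $\varepsilon$-accurate. Writing $W'$ and $\theta_v'$ for the objects built from $\nu$, the same lemma bounds the disagreement by
$$2\,\mathbb E\|W_T-W_T'\|_1+CT\eta.\tag{5.5}$$

It remains to estimate the first term. Fix $\lambda\in(0,1/4]$.

*Step 1: a bound summed over time.* Put
$$I_\lambda=\mathbb E\Phi_\lambda\big(\ell_{T+1}(Y_{t_{T+1}})\big),\qquad \mathcal E_k(y)=1_{\{|\ell_k(y)-1|\le\lambda\}}\,\mathbb E\min(\lambda^2,|\theta_{k,y}-\theta'_{k,y}|^2).$$
By (4.3) and data processing,
$$I_\lambda\le\min\{8\lambda\delta,\ 9H^2(\mu,\nu)\}.\tag{5.6}$$
Apply Lemma 4.1 with $c=\ell_k(y)$. When $|c-1|>\lambda$, the right side of that lemma is still nonnegative by Jensen's inequality, while $\mathcal E_k(y)=0$. Thus
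$$\mathbb E\mathcal E_k(Y_{t_k})\le5e^6\Big(\mathbb E\Phi_\lambda(\ell_{k+2}(Y_{t_{k+2}}))-\mathbb E\Phi_\lambda(\ell_k(Y_{t_k}))\Big).$$
The sum over $k$ telescopes, and so
$$\sum_{k<T}\mathbb E\mathcal E_k(Y_{t_k})\le CI_\lambda.\tag{5.7}$$

*Step 2: most of the mass is calm.* Call a label $v$ of length less than $T$ *calm* if every prefix $u$ of $v$, including $v$ itself, satisfies
$$|\ell_{|u|}(y_u)-1|\le\lambda\qquad\text{and}\qquad|\theta_u-\theta_u'|\le\lambda.$$
We bound the expected $W_T$-mass of the labels whose parent is not calm.

By (5.4) and Doob's inequality for the submartingale $\Phi_\lambda(\ell_k(Y_{t_k}))$, violations of the first condition account for at most $I_\lambda/\lambda^2$.

Next consider a prefix $u$ that satisfies the first condition and violates the second. Given the earlier randomness and $B_u$, its descendants of length $T$ have expected mass $W(u)$. By Markov's inequality and (5.4), such prefixes account for at most $\lambda^{-2}\sum_k\mathbb E\mathcal E_k(Y_{t_k})$.

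By (5.7), the total is at most $CI_\lambda/\lambda^2$.

*Step 3: a hybrid cloud.* Define $W^\circ$ by (5.3), using $\theta_v$ at calm labels and $\theta'_v$ at all others. Then $W^\circ=W$ at the root and at every label with a calm parent. Put
$$d_k=\mathbb E\|\sqrt{W_k^\circ}-\sqrt{W_k'}\|_2^2,\qquad d_0=0.$$
For numbers $p,p'\ge0$ and random clouds $\Gamma,\Gamma'$ of expected mass one,
$$\mathbb E\|\sqrt{p\Gamma}-\sqrt{p'\Gamma'}\|_2^2=(\sqrt p-\sqrt{p'})^2+\sqrt{pp'}\;\mathbb E\|\sqrt\Gamma-\sqrt{\Gamma'}\|_2^2 .$$
Apply this at each $v$ of length $k$, conditionally on the earlier randomness and $B_v$. If $v$ is not calm, the last term vanishes. If $v$ is calm, Proposition 3.3(2) bounds it by
$$\tfrac12\big(W(v)+W'(v)\big)\min(\lambda^2,|\theta_v-\theta_v'|^2)\,1_{\{|\ell_k(y_v)-1|\le\lambda\}}.$$

Now average over $B_v$, and use (5.4) for both $\mu$ and $\nu$. The sum of these terms has expectation at most
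$$\tfrac12\,\mathbb E\big[(1+\ell_k(Y_{t_k}))\,\mathcal E_k(Y_{t_k})\big]\le2\,\mathbb E\mathcal E_k(Y_{t_k}).$$
Lemma 3.2(3) then gives
$$d_{k+1}\le(1+1/T)\big(d_k+2\,\mathbb E\mathcal E_k(Y_{t_k})\big).$$
By (5.7), $d_T\le CI_\lambda$.

*Step 4: integration over $\lambda$.* For $\lambda\in(0,1)$, put
$$G(\lambda)=\mathbb E\sum_{|v|=T}W(v)\,1_{\{W'(v)<(1-\lambda)W(v)\}}.$$
If a label counted here has a calm parent, then $(\sqrt{W^\circ(v)}-\sqrt{W'(v)})^2\ge\lambda^2W(v)/4$. For $\lambda\le1/4$, Steps 2 and 3 and (5.6) therefore yield
$$G(\lambda)\le\min\Big\{1,\ \frac{CI_\lambda}{\lambda^2}\Big\}\le\min\Big\{1,\ \frac{C\delta}\lambda,\ \frac{CH^2(\mu,\nu)}{\lambda^2}\Big\}.$$
Both $W_T$ and $W_T'$ have expected mass one, and $G$ is nonincreasing. Hence
$$\mathbb E\|W_T-W'_T\|_1=2\int_0^1G(\lambda)\,d\lambda\le8\int_0^{1/4}G(\lambda)\,d\lambda\le C\min\{\varphi(\delta),H(\mu,\nu)\}.$$
With (5.5), this completes the proof. ∎

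## 6. Log-concave measures, the cube, and optimization

We use the following standard result on ordinary sampling.

**Theorem 6.1** ([GLS88, LV06]). *An $(R,r,b)$-presented log-concave measure can be sampled to total variation error $\eta$ at cost $\operatorname{poly}(n,\log(bR/r),1/\eta)$.*

The dependence on $b$ is logarithmic for the following reason. The ellipsoid method finds $x_1$ with $V(x_1)\le\inf V+1$. By convexity, $V\le\inf V+2$ on the ball of radius $r/b$ around $x_1+(x_0-x_1)/b$. The rounding and sampling algorithms of [LV06] then apply.

**Lemma 6.2.** *If $\mu$ is $(R,r,b)$-presented, then*
$$\mathrm{TV}\big(\mu,\mu*N(0,I/t)\big)\le\frac{(n+b)\sqrt{n/t}}r.$$

*Proof.* Let $f$ be the density of $\mu$. Take $v$ with $0<|v|<r$, and put $\lambda=|v|/r$ and $x'=x_0+(x-x_0)/(1-\lambda)$. Both $x$ and $x+v$ have the form $(1-\lambda)x'+\lambda z$ with $z\in\mathbb B(x_0,r)$. Convexity gives
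$$\min(f(x),f(x+v))\ge e^{-\lambda b}f(x').$$
The right side integrates to $e^{-\lambda b}(1-\lambda)^n\ge1-(n+b)\lambda$. Translation by $v$ thus changes $\mu$ by at most $(n+b)|v|/r$ in total variation. This bound is trivial for $|v|\ge r$. Average it over $v\sim N(0,I/t)$. ∎

*Proof of Theorem 2.6.* Take $t_k=2^{k-1}/R^2$ for $k\ge1$. Every tilt has covariance at most $R^2I=\Delta_0^{-1}I$. For $k\geq1$ and $t\ge t_k$, the Brascamp–Lieb inequality [BL76] gives
$$\operatorname{Cov}(\mu_{t,y})\preceq t^{-1}I\preceq\Delta_k^{-1}I.$$
Thus Assumption 2.3 holds. By Lemma 6.2, some $T=O(\log\kappa)$ makes $\mu*N(0,I/t_T)$ lie within $\varepsilon/2$ of $\mu$.

The tilt $\mu_{t,y}$ is $(R,r,b')$-presented with $b'=b+2R|y|+tR^2$. For the calls made in Theorem 2.4 we have $\log b'=O(\log\kappa)$. So Theorem 6.1 implements the tilt oracle at cost $\operatorname{poly}(n,1/\varepsilon,\log\kappa)$ per call. Apply Theorem 2.4 with $\varepsilon/2$. ∎

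*Proof of Theorem 2.7.* On the cube, $\mu_{t,y}=\mu_{0,y}$. So Assumption 2.3 holds with $R=\sqrt n$ and $t_k=k/\Lambda$. Apply Theorem 2.4 with $\varepsilon/2$, and return the coordinatewise sign of the output. The signs of $X+N(0,I/t_T)$ recover $X$ except with probability $ne^{-t_T/2}\le\varepsilon/2$. Taking signs cannot increase the disagreement. ∎

*Proof of Theorem 2.10.* We use the regularized exponential mechanism, as in [GLL22]. Put $\beta=4(n+\log(4/\rho))/\alpha$. Let $F_N$ be the empirical loss, and define measures on $K$ by
$$\mu_N\propto e^{-\beta(F_N+\alpha|x|^2/2)},\qquad\mu_\infty\propto e^{-\beta(F+\alpha|x|^2/2)}.$$
Both are $(1,r,3\beta)$-presented. The algorithm returns $\mathsf A(\mu_N)$, where $\mathsf A$ is the sampler of Theorem 2.6(2) with $\varepsilon=\rho/8$. The run $\mathsf A(\mu_\infty)$ is used only in the analysis.

*Replicability.* The measure $\mu_N$ is $\alpha\beta$-strongly log-concave. Its logarithmic Sobolev inequality [BE85] gives
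$$H^2(\mu_\infty,\mu_N)\le\mathrm{KL}(\mu_\infty\|\mu_N)\le\frac\beta{2\alpha}\int|\nabla F_N-\nabla F|^2\,d\mu_\infty .$$
For almost every $x$, the gradients $\nabla f(x,z)$ exist almost surely, have norm at most one, and have mean $\nabla F(x)$. The right side therefore has expectation at most $\beta/(2\alpha N)$.

Taking $N=\lceil C\beta/(\alpha\rho^2)\rceil$, we obtain $\mathbb P(\mathsf A(\mu_N)\ne\mathsf A(\mu_\infty))\le\rho/4$. Two independent samples thus lead to different outputs with probability at most $\rho/2$.

*Accuracy.* Let $\bar F$ be $F+\alpha|x|^2/2$ minus its minimum over $K$, attained at $x^*$. Convexity gives $\bar F((x+x^*)/2)\le\bar F(x)/2$. A change of variables then gives
$$\int_Ke^{-\beta\bar F/2}\le2^n\int_Ke^{-\beta\bar F}.$$
By Markov's inequality, $\mu_\infty(\bar F>\alpha/2)\le2^ne^{-\alpha\beta/4}\le\rho/4$. On $\{\bar F\le\alpha/2\}$ we have $F\le\min_KF+\alpha$. The total failure probability is at most $\rho/4+\rho/8+\rho/4<\rho$. ∎
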